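\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\length}{length}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
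\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\title{Random walk speed is a proper function on twist-free components of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a semisimple Lie group $G$ and an admissible random walk with finite first moment on a finitely generated group. Each representation of the group into $G$ gives a random walk on the symmetric space of $G$. We determine the components of the character variety on which the speed of this walk is proper: either the speed grows like the joint displacement of the generators, or it is constant along an explicit divergent path. For surface groups, the first alternative holds on all Hitchin, maximal and positive components, and on all components of nonzero Euler number for $\PSL_2(\R)$. The key step is a convergence theorem for Lyapunov exponents which is uniform over all linear representations of a given dimension.
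\end{abstract}

\section{Introduction and statements of results}

Let $\Gamma$ be a group with a finite symmetric generating set $S\ni 1$ and word length $|\cdot|$. Let $\mu$ be a probability measure on $\Gamma$. We assume that $\mu$ is \emph{admissible}, meaning that its support generates $\Gamma$ as a semigroup, and that $m_1=\sum_g\mu(g)|g|$ is finite. Write $Z_n=g_1\dotsm g_n$, where the $g_i$ are independent with law $\mu$.

Let $G$ be a connected semisimple Lie subgroup of $\SL_d(\R)$, with Lie algebra $\fg$ and symmetric space $(X,o)$. The \emph{speed} and the \emph{joint displacement} of a representation $\rho:\Gamma\to G$ are
\[
\ell(\rho)=\lim_{n\to\infty}\frac1n\dist(o,\rho(Z_n)o),
\qquad
R(\rho)=\inf_{x\in X}\max_{s\in S}\dist(x,\rho(s)x),
\]
where the limit is almost sure. The triangle inequality gives $\ell\le m_1R$. An inequality in the other direction says that the long steps of the walk do not cancel each other.

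Azemar, Gadre, Gou\"ezel, Haettel, Lessa and Uyanik~\cite{AGGHLU} proved that $\ell\ge cR$ on the Teichm\"uller space $\T(M)$ of a closed surface $M$, so that $\ell$ is proper there. Azemar~\cite{Az} obtained sharp comparisons with the Teichm\"uller distance. Recently, Fujiwara and Tanaka~\cite{FT} proved $\ell\ge cR$, with an explicit constant, for all discrete, faithful, non-elementary actions on Hadamard manifolds of pinched negative curvature, and for a class of weakly acylindrical actions on hyperbolic spaces. These results rest on Gou\"ezel's pivoting technique~\cite{Gou} in Gromov hyperbolic spaces.

We allow $G$ to have any rank, and we do not assume discreteness. There is then an obstruction to properness. Call a subalgebra of $\fg$ \emph{split} if it consists of commuting matrices that are diagonalizable over $\R$.

\begin{definition}
A \emph{twist} of $\rho$ is a split subalgebra $\fa\subset\fg$ normalized by $\rho(\Gamma)$, together with an unbounded map $u:\Gamma\to\fa$ such that
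\[
u(gh)=u(g)+\Ad\rho(g)\,u(h)\quad\text{for all }g,h\in\Gamma,
\qquad u(Z_n)/n\to0\quad\text{almost surely.}
\]
\end{definition}

The last condition is a linear equation in $u$, see~\eqref{eq:drift}. Given a twist, the representations $\rho^t(g)=\exp(tu(g))\rho(g)$ diverge as $t\to\infty$, and they all have the same speed. Our main theorem says that there is no other obstruction. For an invariant subset $\cC\subset\Hom(\Gamma,G)$, let $\cC/\!/G$ be its largest Hausdorff quotient under conjugation.

\begin{maintheorem}[Criterion for properness]\label{thm:main}
For a connected component $\cC$ of $\Hom(\Gamma,G)$, the following are equivalent.
\begin{enumerate}
\item The function $\ell:\cC/\!/G\to[0,+\infty)$ is proper.
\item There is $c>0$ such that $\ell(\rho)\ge cR(\rho)-c^{-1}$ for all $\rho\in\cC$.
\item No representation in $\cC$ has a twist.
\end{enumerate}
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ hold for every closed, conjugation invariant, semialgebraic set $\cC\subset\Hom(\Gamma,G)$.
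\end{maintheorem}

For example, if all finite index subgroups of $\Gamma$ have finite abelianization, there are no twists, and the speed is proper on the whole character variety for every $G$. For surface groups the criterion does not involve $\mu$.

\begin{maintheorem}[Surface groups]\label{thm:surface}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least two. The speed is proper on a component if and only if no representation in this component normalizes a nonzero split subalgebra. In particular:
\begin{enumerate}
\item For $G=\PSL_2(\R)$, the speed is proper on a component if and only if its Euler number is nonzero.
\item On every Hitchin component, every maximal component and every component of $\Theta$-positive representations, the speed is proper and satisfies $cR\le\ell\le m_1R$ for some $c>0$.
\end{enumerate}
\end{maintheorem}

The properness theorem of~\cite{AGGHLU} is the case of extremal Euler number in (1). In higher rank, discreteness is not a sufficient hypothesis. For $G=\PSL_2(\R)^2$, the product of a Teichm\"uller component and the component of Euler number zero consists of discrete faithful representations, and the speed is not proper on it.

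As in~\cite{AGGHLU}, we argue by passing to a rescaled limit. Our limits are linear representations over a non-Archimedean field. They may be reducible, so we need a continuity statement with no assumption on the limit. For $\rho:\Gamma\to\GL_d(\C)$, let $\lambda(\rho)=\lim\frac1n\Ebb\log\|\rho(Z_n)\|$ be the top Lyapunov exponent, where $\|\cdot\|$ is the operator norm for the maximum norm on $\C^d$.

\begin{maintheorem}[Uniform convergence of Lyapunov exponents]\label{thm:uniform}
For every $d$ there is a sequence $\epsilon_n\to0$ such that, for all $n$ and all representations $\rho:\Gamma\to\GL_d(\C)$,
\[
0\le\frac1n\Ebb\log\|\rho(Z_n)\|-\lambda(\rho)\le\epsilon_n\Bigl(1+\max_{s\in S}\log\|\rho(s)\|\Bigr).
\]
Here it is enough that the support of $\mu$ generates $\Gamma$ as a group.
\end{maintheorem}

On bounded sets of representations, Theorem~\ref{thm:uniform} amounts to the continuity of $\lambda$. For finitely supported $\mu$, this is a case of the theorems of Bocker-Neto and Viana~\cite{BV} ($d=2$) and of Avila, Eskin and Viana~\cite{AEV} (all $d$); see~\cite{Bar} for recent quantitative results. The new content is at infinity, although our short proof does not use these theorems. Its main idea is to choose coordinates in which every irreducible subrepresentation of the limit has the top exponent. This is modelled on Ribet's lattice lemma~\cite{Rib}, and it makes the argument of Furstenberg and Kifer~\cite{FK} applicable.

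\begin{corollary}[Continuity at infinity]\label{cor:infinity}
\leavevmode
\begin{enumerate}
\item Let $\rho_k:\Gamma\to G$, $o_k\in X$ and $t_k\in(0,1]$. Suppose that $t_k\dist(o_k,\rho_k(g)o_k)$ has a finite limit $D(g)$ for every $g\in\Gamma$. Then $t_k\ell(\rho_k)$ converges to the almost sure limit of $D(Z_n)/n$. In particular $\ell$ is continuous.
\item Let $\rho_z:\Gamma\to\GL_d(\C)$, $0<|z|<1$, be a holomorphic family whose matrix entries are meromorphic at $0$. Let $\rho_{\mathrm{na}}$ be the corresponding representation over $\C(\!(z))$, with the absolute value $e^{-\mathrm{ord}}$. Then $\lambda(\rho_z)/\log|z|^{-1}\to\lambda(\rho_{\mathrm{na}})$ as $z\to0$.
\end{enumerate}
\end{corollary}

Part (1) is an analogue for symmetric spaces of the semicontinuity theorem of~\cite{AGGHLU}, and it does not require the limit to be non-elementary. Part (2) was proved for $\SL_2(\C)$ by Dujardin and Favre~\cite[Theorem A]{DF}, under a slightly stronger moment condition. They asked for an extension to higher dimensions.

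In Section~\ref{sec:questions} we return to $\T(M)$. We show that the speed is strictly convex along Weil--Petersson geodesics and has a unique minimum, which answers the two questions at the end of~\cite{AGGHLU}.

\section{Preliminaries}

\subsection{Symmetric spaces and twists}

After a conjugation, $G$ is stable under transposition. Then $X=Go$ is totally geodesic in the space $Y=\SL_d(\R)/\mathrm{SO}(d)$ of Euclidean norms of covolume one. We use the induced metric, normalized so that $\dist(o,Ao)$ is the Euclidean length of the vector of logarithms of the singular values of $A$. Thus $\lambda\le\ell$. The nearest point projection $Y\to X$ is $G$-equivariant and $1$-Lipschitz, so $R(\rho)$ can also be computed in $Y$.

The group $G$ is the identity component of the real points of an algebraic group $\mathbf G$. Hence $\Hom(\Gamma,G)$ is a closed semialgebraic subset of $M_d(\R)^S$. Its connected components are closed, semialgebraic and conjugation invariant.

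Let $E$ be a finite-dimensional real $\Gamma$-module on which a finite index normal subgroup $\Gamma_0$ acts trivially. Restriction of cocycles is an isomorphism
\begin{equation}\label{eq:restriction}
H^1(\Gamma,E)\cong\Hom(\Gamma_0,E)^\Gamma.
\end{equation}
So a cocycle $u$ is unbounded if and only if it is not a coboundary, if and only if $u|_{\Gamma_0}\ne0$. We have $u(Z_n)=\sum_{j\le n}Z_{j-1}\cdot u(g_j)$. The ergodic theorem for the Markov chain $(Z_{j-1}\Gamma_0,g_j)$ gives, almost surely,
\begin{equation}\label{eq:drift}
\frac{u(Z_n)}n\longrightarrow\pi\Bigl(\sum_g\mu(g)u(g)\Bigr),
\end{equation}
where $\pi:E\to E^\Gamma$ is the average over $\Gamma/\Gamma_0$. These remarks apply to a split subalgebra $\fa$ normalized by $\rho(\Gamma)$, since $\Gamma$ permutes the finitely many weights of $\fa$ on $\R^d$, and these span $\fa^*$.

\begin{lemma}\label{lem:twist}
If $(\fa,u)$ is a twist of $\rho$, then $\rho^t(g)=\exp(tu(g))\rho(g)$ is a path of representations with $\ell(\rho^t)=\ell(\rho)$. There is $\gamma\in\Gamma$ such that the spectral radius of $\rho^t(\gamma)$ tends to infinity as $t\to+\infty$.
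\end{lemma}

\begin{proof}
The cocycle identity shows that $\rho^t$ is a representation. The distances from $o$ to $\rho^t(Z_n)o$ and to $\rho(Z_n)o$ differ by at most $\dist(o,\exp(-tu(Z_n))o)=o(n)$. Now take $\gamma\in\Gamma_0$ with $u(\gamma)\ne0$. The matrix $u(\gamma)$ is diagonalizable and traceless, so it has a positive eigenvalue. Since it commutes with $\rho(\gamma)$, the matrix $\rho^t(\gamma)$ has an eigenvalue which grows exponentially in $t$.
\end{proof}

\subsection{Lyapunov exponents over valued fields}

Let $K$ be a field which is complete for a nontrivial absolute value. We do not assume that it is locally compact. We give $K^d$ the maximum norm and matrices the operator norm. For $\rho:\Gamma\to\GL_d(K)$, put
\[
a_n(\rho)=\Ebb\log\|\rho(Z_n)\|,\qquad
b_n(\rho)=\inf_{\|v\|=1}\Ebb\log\|\rho(Z_n)v\|,\qquad
\lambda(\rho)=\lim\frac{a_n(\rho)}n.
\]
By Kingman's theorem, $\frac1n\log\|\rho(Z_n)\|\to\lambda(\rho)$ almost surely, and the same holds for the products $L_n=g_n\dotsm g_1$. The sequence $a_n$ is subadditive, $b_n$ is superadditive, and $b_n\le a_n$. Hence $b_n/n$ converges and
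\begin{equation}\label{eq:sandwich}
b_n(\rho)/n\le\lambda(\rho)\le a_n(\rho)/n\qquad\text{for all }n.
\end{equation}

The exponent is invariant under conjugation, and does not increase on passing to a subrepresentation or a quotient. It equals the largest exponent of a composition factor. Indeed, put $\rho$ in block triangular form, and conjugate by diagonal matrices so that the off-diagonal blocks tend to zero. Dominated convergence gives $\lambda(\rho)\le a_n(\rho^{ss})/n$ for every $n$, where $\rho^{ss}$ is the block diagonal part.

\subsection{Rescaled limits}\label{sec:limits}

The following construction is standard; see~\cite{Par,BIPP,FG} for its use in the study of degenerations. Fix a nonprincipal ultrafilter $\omega$ on $\N$ and a sequence $t_k\in(0,1]$. ``For most $k$'' will mean for all $k$ in a set belonging to $\omega$. Call a sequence of complex numbers $(z_k)$ \emph{moderate} if $\sup_k|z_k|^{t_k}<\infty$. On the ring of moderate sequences, $|z|=\lim_\omega|z_k|^{t_k}$ is a multiplicative seminorm. The quotient $K_\omega$ by its kernel is a complete valued field containing $\C$. It is algebraically closed, because the roots of monic polynomials of fixed degree with moderate coefficients are moderate.

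The classes of real sequences form a subfield $F\supset\R$ with $K_\omega=F\oplus iF$. So $F$ is real closed, and the class of a nonnegative sequence is nonnegative. Complex conjugation induces an isometric automorphism of $K_\omega$. The classes $\theta(x)$ of $(e^{x/t_k})$ define a homomorphism $\theta:\R\to F^*$ with $|\theta(x)|=e^x$.

A sequence $\rho_k:\Gamma\to\GL_d(\C)$ is \emph{moderate} if the entries of $\rho_k(s)$ are moderate for all $s\in S$. It then defines $\rho_\omega:\Gamma\to\GL_d(K_\omega)$, with $\|\rho_\omega(g)\|=\lim_\omega\|\rho_k(g)\|^{t_k}$. We have
\begin{equation}\label{eq:finitetime}
\lim_\omega t_ka_n(\rho_k)=a_n(\rho_\omega),\qquad
\lim_\omega t_kb_n(\rho_k)\ge b_n(\rho_\omega).
\end{equation}
Indeed, $t_k\bigl|\log\|\rho_k(g)v\|\bigr|\le C|g|$ for all unit vectors $v$, so the sums defining the expectations converge uniformly in $k$. For the second statement, take unit vectors $v_k$ which realize $b_n(\rho_k)$, and evaluate on their class.

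The next result is the form of Theorem~\ref{thm:uniform} that we use. It is proved in Section~\ref{sec:continuity}, which does not depend on Section~\ref{sec:proper}.

\begin{proposition}\label{prop:limit}
For every moderate sequence of representations, $\lim_\omega t_k\lambda(\rho_k)=\lambda(\rho_\omega)$.
\end{proposition}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:surface}}\label{sec:proper}

\subsection{Representations with zero exponent}

We need Furstenberg's positivity theorem~\cite{Fur} over $K_\omega$. For $d=2$ see~\cite{DF}. Izeki~\cite{Ize} has a related result for actions on CAT(0) spaces, for symmetric measures with a second moment. We give a direct proof, in which an independent block of the walk plays the role of a Schottky set in~\cite{Gou}. A representation is \emph{strongly irreducible} if every proper nonzero subspace has an infinite orbit.

\begin{lemma}\label{lem:furstenberg}
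Let $K$ be algebraically closed and let $\rho:\Gamma\to\GL_d(K)$ be strongly irreducible, with $|\det\rho|=1$ and $\lambda(\rho)=0$. Then $\rho(\Gamma)$ is bounded.
\end{lemma}

\begin{proof}
We may assume $d\ge2$, and we omit $\rho$ from the notation. For $A\in\rho(\Gamma)$ we have $\|A\|\ge1$, and $\|A^{-1}\|\le C\|A\|^{d-1}$ by Cramer's rule. Replacing $\mu$ by $(\mu+\delta_1)/2$ halves the exponent. So we may assume that every finite subset of $\Gamma$ lies in the support of some $\mu^{*i}$.

\medskip
\emph{Claim 1: Let $q_j(m)$ be the supremum of $\Pbb(Z_mv\in W)$ over $v\ne0$ and subspaces $W$ of dimension $j$. Then $q_{d-1}(m)\to0$.}

The identity
\begin{equation}\label{eq:markov}
\Pbb(Z_mv\in W)=\sum_g\mu^{*i}(g)\,\Pbb(Z_{m-i}v\in g^{-1}W)
\end{equation}
shows that $q_j(m)$ is nonincreasing in $m$. Suppose that the claim fails, and let $j\ge1$ be minimal with $q=\lim_mq_j(m)>0$. Choose $v_m,W_m$ with $\Pbb(Z_mv_m\in W_m)\to q$. Fix $N>1/q$, and $i$ with $S^N\subset\supp\mu^{*i}$. Each probability on the right of~\eqref{eq:markov} is at most $q_j(m-i)=q+o(1)$. Therefore $\Pbb(Z_{m-i}v_m\in g^{-1}W_m)\to q$ for all $g\in S^N$. The orbit of $W_m$ is infinite, so at least $N$ of these subspaces $g^{-1}W_m$ are distinct. The corresponding events have pairwise intersections of probability at most $q_{j-1}(m-i)\to0$. Hence $Nq\le1$, a contradiction.

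\medskip
\emph{Claim 2: There are $m$ and $c>0$ such that $\Pbb(\|AZ_mv\|\ge c\|A\|)\ge1-\frac1{2d}$ for all matrices $A$ and all unit vectors $v$.}

Choose $m$ with $q_{d-1}(m)<\frac1{4d}$, and a finite set $B$ with $\mu^{*m}(B)>1-\frac1{4d}$. Let $B'\subset B$ have $\mu^{*m}(B')\ge\frac1{4d}$. The bilinear forms $(f,v)\mapsto f(gv)$, for $g\in B'$, have no common zero with $f\ne0$ and $v\ne0$. By the Nullstellensatz, the ideal they generate contains a power of each product $f_av_b$ of coordinates. Hence $\max_{g\in B'}|f(gv)|\ge c'>0$ whenever $f$ and $v$ have maximum norm one. As there are finitely many $B'$, we can take $c'$ independent of $B'$. For such $f,v$, the set $\{g\in B:|f(gv)|<c'\}$ therefore has measure less than $\frac1{4d}$. The claim follows by taking $f$ proportional to a row of $A$ containing its largest entry.

\medskip
\emph{Claim 3: There is $C_2$ such that $\Ebb\log\|Z_n^{\pm1}\|\le C_2$ for all $n$.}

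Let $A\in\rho(\Gamma)$ and $\|v\|=1$. Outside the event of Claim 2, we use $\|AZ_mv\|\ge\|A^{-1}\|^{-1}\|Z_m^{-1}\|^{-1}$. This gives
\[
\Ebb\log\|AZ_mv\|\ge\Bigl(1-\frac1{2d}-\frac{d-1}{2d}\Bigr)\log\|A\|-C_1=\frac12\log\|A\|-C_1,
\]
with $C_1$ independent of $A$ and $v$. Averaging over $A$ with the law of $Z_n$, we get $b_{n+m}\ge a_n/2-C_1$. But $b_{n+m}\le0$ by~\eqref{eq:sandwich}. So $a_n$ is bounded, and Cramer's rule handles the inverses.

\medskip
Suppose now that $\rho(\Gamma)$ is unbounded. Almost surely, every element of $\Gamma$ occurs as $Z_i^{-1}Z_j$ for some $i<j$, so $\sup_n\|Z_n\|=\infty$. Let $\tau$ be the first time at which $\log\|Z_\tau\|\ge3C_2+1$. On $\{\tau\le n\}$ we have $\log\|Z_n\|\ge\log\|Z_\tau\|-\log\|(Z_\tau^{-1}Z_n)^{-1}\|$. The Markov property and Claim 3 give $C_2\ge a_n\ge\Pbb(\tau\le n)(2C_2+1)$. This is absurd for large $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

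The function $\ell$ is conjugation invariant, and continuous by Corollary~\ref{cor:infinity}, so it descends to $\cC/\!/G$. The same holds for the spectral radius of $\rho(\gamma)$. Lemma~\ref{lem:twist} thus gives $(1)\Rightarrow(3)$ when $\cC$ is a component. If (2) holds, then $R$ is bounded on each sublevel set of $\ell$. Such a set can be conjugated into a compact subset of $\cC$, which gives (1).

It remains to prove $(3)\Rightarrow(2)$ for a closed invariant semialgebraic set $\cC$. Suppose that (2) fails. Then there are $\rho_k\in\cC$ with
\[
R_k=R(\rho_k)\to\infty,\qquad\ell(\rho_k)/R_k\to0.
\]
We may assume that $R_k\ge1$ and, after conjugating, that $\dist(o,\rho_k(s)o)\le R_k+1$ for all $s\in S$. With $t_k=1/R_k$ the sequence is moderate. Write $K=K_\omega$. Proposition~\ref{prop:limit} gives $\lambda(\rho_\omega)=0$. We will produce a twist, first over $F$ and then over $\R$.

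\begin{lemma}\label{lem:unbounded}
Some composition factor of $\rho_\omega$ is unbounded.
\end{lemma}

\begin{proof}
Otherwise, expanding products of block triangular matrices gives $\|\rho_\omega(g)\|\le C(1+|g|)^d$. Fix $0<\epsilon<d^{-1/2}$, and $n$ with $\|\rho_\omega(w)\|<e^{\epsilon n}$ for all $w\in S^n$. For most $k$ we have $\|\rho_k(w)\|\le e^{\epsilon nR_k}$ on $S^n$. Each $\rho_k(s)$ then has operator norm at most $e^{\epsilon R_k}$ for the norm
\[
v\mapsto\max_{0\le j<n}\ \max_{w\in S^j}e^{-\epsilon jR_k}\|\rho_k(w)v\|
\]
on $\R^d$. By John's theorem, this norm is within a factor $\sqrt d$ of a Euclidean one. Since $S$ is symmetric, the corresponding point of $Y$ is moved at most $\sqrt d\,(\epsilon R_k+\log d)$ by each generator. So $R_k\le\sqrt d\,(\epsilon R_k+\log d)$, which is false for large $k$.
\end{proof}

Let $\cC(F)$ be the set defined over $F$ by the same formula as $\cC$. We use the Tarski--Seidenberg principle: a first order sentence with real parameters holds in $\R$ if and only if it holds in $F$ \cite[Chapter 5]{BCR}. For instance, the points of $\cC(F)$ are representations $\Gamma\to\mathbf G(F)$.

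\begin{lemma}\label{lem:semisimple}
There is a completely reducible $\rho\in\cC(F)$ with the same composition factors over $K$ as $\rho_\omega$.
\end{lemma}

\begin{proof}
A closed semialgebraic set is a finite union of sets of the form $\{p_1\ge0,\dots,p_l\ge0\}$ \cite[Theorem 2.7.2]{BCR}. One of these contains $\rho_k$ for most $k$, so $\rho_\omega\in\cC(F)$.

The closure of the $G$-conjugacy class of a real representation contains a completely reducible one~\cite{Ric}. Thus every element of $\cC$ has the same character as a completely reducible element of $\cC$. This is a first order sentence: complete reducibility is a first order condition, and by Hilbert's basis theorem equality of characters can be tested on a fixed finite subset of $\Gamma$. So the sentence holds over $F$. In characteristic zero, the character determines the composition factors.
\end{proof}

Fix this $\rho$. It is unbounded and $\lambda(\rho)=0$. Let $\mathbf H\subset\mathbf G$ be the Zariski closure of $\rho(\Gamma)$, which is a reductive group defined over $F$. Put $\Gamma_0=\rho^{-1}(\mathbf H^0)$. Write $\mathbf H^0=\mathbf Z\mathbf D$, where $\mathbf Z$ is the connected center and $\mathbf D$ is the derived group. For $\gamma\in\Gamma_0$ we can write $\rho(\gamma)=z(\gamma)h(\gamma)$ with $z(\gamma)\in\mathbf Z(K)$ and $h(\gamma)\in\mathbf D(K)$, uniquely up to the finite group $\mathbf Z\cap\mathbf D$. Let $X_*(\mathbf Z)$ be the lattice of cocharacters. The formula
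\[
\langle\chi,u(\gamma)\rangle=\log|\chi(z(\gamma))|\qquad\text{for all characters $\chi$ of $\mathbf Z$}
\]
defines a homomorphism $u:\Gamma_0\to X_*(\mathbf Z)\otimes\R$, which is equivariant for the conjugation actions of $\Gamma$.

Let $\tau_1<\tau_2<\dotsb$ be the return times of the walk to $\Gamma_0$. Then $\tau_n/n\to[\Gamma:\Gamma_0]$, and $Z_{\tau_n}$ is a random walk on $\Gamma_0$. It is admissible, and it has finite first moment by Wald's identity.

\begin{lemma}\label{lem:u}
We have $u\ne0$, and $u(Z_{\tau_n})/n\to0$ almost surely.
\end{lemma}

\begin{proof}
Decompose $K^d=\bigoplus V_i$ into irreducible $\mathbf H^0$-modules. Each $V_i$ is strongly irreducible under $\Gamma_0$, because finite index subgroups of $\Gamma_0$ have Zariski dense image in $\mathbf H^0$. The torus $\mathbf Z$ acts on $V_i$ by a character $\chi_i$, and $\mathbf D$ acts with determinant one. So
\[
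u_i(\gamma):=\langle\chi_i,u(\gamma)\rangle=\frac1{\dim V_i}\log\bigl|\det(\rho(\gamma)|_{V_i})\bigr|.
\]
Since $\lambda(\rho)=0$ and $\det\rho=1$, we have $\log\|\rho(Z_{\tau_n})^{\pm1}\|=o(n)$ almost surely. Hence $u_i(Z_{\tau_n})=o(n)$. The $\chi_i$ generate the character group of $\mathbf Z$, which proves the second assertion.

The representation $\gamma\mapsto\theta(-u_i(\gamma))\rho(\gamma)|_{V_i}$ of $\Gamma_0$ is strongly irreducible, has determinant of absolute value one, and has exponent zero. It is bounded by Lemma~\ref{lem:furstenberg}. If $u$ were zero, then $\rho(\Gamma_0)$, and hence $\rho(\Gamma)$, would be bounded.
\end{proof}

Complex conjugation is an isometry of $K$ and fixes $\rho(\gamma)$. It therefore fixes $z(\gamma)$ up to torsion, and so it fixes $u(\gamma)$. Thus $u$ takes values in $E=\Lambda\otimes\R$, where $\Lambda\subset X_*(\mathbf Z)$ is the lattice of cocharacters defined over $F$. This lattice is $\Gamma$-invariant. Choose a basis of it, and let $\sigma:\Gamma\to\GL_r(\Z)$ describe the action. By~\eqref{eq:restriction}, $u$ extends to an unbounded cocycle $u:\Gamma\to E$. The limit~\eqref{eq:drift} is zero, since it is zero along the times $\tau_n$.

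The derivatives of the basis cocharacters are matrices $Y_1,\dots,Y_r\in\fg\otimes F$. They are linearly independent, commute, are diagonalizable over $F$, and satisfy
\[
\rho(s)Y_j\rho(s)^{-1}=\sum_i\sigma(s)_{ij}Y_i\qquad(s\in S).
\]
For our fixed integer matrices $\sigma(s)$, the existence of $\rho\in\cC$ and $Y_1,\dots,Y_r$ with these properties is a first order sentence. It holds over $F$, hence over $\R$. We obtain a real representation in $\cC$ which normalizes a split subalgebra isomorphic to $E$ as a $\Gamma$-module. Transporting $u$ to this subalgebra gives a twist, so (3) fails. \qed

\subsection{Proof of Theorem~\ref{thm:surface}}

Suppose that $\rho$ normalizes a split subalgebra $\fa$ of dimension $r\ge1$. The group $\Gamma$ has a presentation with at least four generators and one relation, so the cocycles $\Gamma\to\fa$ form a space of dimension at least $3r$. Those for which the limit~\eqref{eq:drift} vanishes form a subspace of dimension at least $3r-\dim\fa^\Gamma$. The coboundaries have dimension $r-\dim\fa^\Gamma$. Hence $\rho$ has a twist, and the criterion follows from Theorem~\ref{thm:main}.

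For $G=\PSL_2(\R)$, the components are the level sets of the Euler number~\cite{Gol}. A representation which normalizes a nonzero split subalgebra preserves a geodesic. A subgroup of index at most two then fixes a point of the circle, so the Euler number is zero. Conversely, the component of Euler number zero contains the trivial representation. This proves (1).

For (2), suppose that $\rho$ normalizes a split subalgebra $\fa\ne0$. The closed noncompact group $\exp\fa$ centralizes the image of a finite index subgroup $\Gamma_0$. If $\rho$ is maximal, so is $\rho|_{\Gamma_0}$, and maximal representations have compact centralizer~\cite[Theorem 5]{BIW}. This is a contradiction.

The $\Theta$-positive representations form a union of components~\cite{GLW,BGLPW}, which includes the Hitchin components. By~\cite{GLW}, they are $\Theta$-Anosov with a positive boundary map, and the stabilizer of a positive triple of flags is compact. The group $\exp\fa$ fixes the attracting flag of $\rho(\gamma)$ for every nontrivial $\gamma\in\Gamma_0$. So it fixes a positive triple, which is again a contradiction.

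Theorem~\ref{thm:main} now gives properness and $\ell\ge cR-c^{-1}$. These representations are quasi-isometric embeddings of a nonamenable group, so $\ell>0$. Being proper and continuous, $\ell$ is bounded away from zero, and the additive constant can be absorbed by decreasing $c$. \qed

\section{Proof of Theorem~\ref{thm:uniform}}\label{sec:continuity}

In this section we only assume that $\mu$ has finite first moment and that its support generates $\Gamma$ as a group.

\subsection{Slow subspaces}

Over $\R$, the next lemma is due to Furstenberg and Kifer~\cite{FK} and to Hennion~\cite{Hen}. Since the projective space over $K$ need not be compact, we work with a space of functions on $\Gamma$.

\begin{lemma}\label{lem:FK}
Let $K$ be a complete valued field, $\rho:\Gamma\to\GL_d(K)$, and $\beta=\lim b_n(\rho)/n$. Then $\rho$ has an irreducible subrepresentation with exponent at most $\beta$.
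\end{lemma}

\begin{proof}
For $v\ne0$ put $h_v(\gamma)=\log(\|\rho(\gamma)v\|/\|v\|)$. Since $|h_v(\gamma)|\le C|\gamma|$, the closure $\cH$ of these functions in $\R^\Gamma$ is compact and metrizable. The group acts continuously on $\cH$ by $(g\cdot h)(\gamma)=h(\gamma g)-h(g)$. The function $\Phi(h)=\sum_g\mu(g)h(g)$ is continuous, and
\begin{equation}\label{eq:birkhoff}
h(L_n)=\sum_{j=1}^n(L_{j-1}\cdot h)(g_j).
\end{equation}
Choose $v_n$ with $\Ebb h_{v_n}(L_n)\le b_n+1$, and let $\nu_n$ be the average of the laws of $L_j\cdot h_{v_n}$ for $0\le j<n$. Then $\int\Phi\,d\nu_n\le(b_n+1)/n$. A weak limit is a stationary measure $\nu$ with $\int\Phi\,d\nu\le\beta$. Minimizing this integral over stationary measures, we may take $\nu$ extremal, hence ergodic. Birkhoff's theorem applied to~\eqref{eq:birkhoff} gives an $h\in\cH$ such that $\lim h(L_n)/n\le\beta$ almost surely.

Write $h=\lim h_{w_j}$ with $\|w_j\|=1$. Then $p(f)=\limsup_j|f(w_j)|$ is a nonzero seminorm on the dual of $K^d$. Choose $v\ne0$ on which all forms in $\ker p$ vanish. Over a complete field, linear forms on a finite-dimensional normed space are bounded, so $|f(v)|\le C'p(f)$ for all $f$. Applying this to the rows of $\rho(\gamma)$ gives $\|\rho(\gamma)v\|\le C'e^{h(\gamma)}$. Hence the subspace
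\[
U=\Bigl\{v:\limsup_n\tfrac1n\log\|\rho(L_n)v\|\le\beta\text{ almost surely}\Bigr\}
\]
is nonzero. Conditioning on $g_1$ shows that $U$ is invariant under $\supp\mu$, hence under $\Gamma$. Using a basis, we see that every irreducible subrepresentation of $U$ has exponent at most $\beta$.
\end{proof}

\subsection{Changing the limit}

\begin{lemma}\label{lem:noether}
There is a finite set $B\subset\Gamma$, containing $1$, with the following property. For each $\gamma\in\Gamma$ there are polynomials $p_{\gamma,w}$ in the entries of the matrices $\rho(s)$, $s\in S$, such that $\rho(\gamma)=\sum_{w\in B}p_{\gamma,w}(\rho)\rho(w)$ for all $\rho:\Gamma\to\GL_d(\C)$.
\end{lemma}

\begin{proof}
Take one $d\times d$ matrix of indeterminates for each $s\in S$, and let $P$ be the polynomial ring in all these indeterminates. The words in these matrices span a submodule of $M_d(P)$. Since $P$ is Noetherian, finitely many words generate it.
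\end{proof}

The following lemma is the main step.

\begin{lemma}\label{lem:ribet}
Let $(\rho_k)$ be moderate and let $T$ be a composition factor of $\rho_\omega$. There is a moderate sequence $\rho'_k:\Gamma\to\GL_r(\C)$, with $r\ge1$, such that $\rho'_k$ is a quotient of $\rho_k$ for most $k$, and every irreducible subrepresentation of $\rho'_\omega$ is isomorphic to $T$.
\end{lemma}

\begin{proof}
Write $K=K_\omega$, and extend representations linearly to group algebras. By the density theorem, there is $\xi\in K[\Gamma]$ which acts as the identity on $T$, and as zero on the composition factors of $\rho_\omega$ not isomorphic to $T$. Represent $\xi$ by $\xi_k\in\C[\Gamma]$, with fixed finite support and moderate coefficients. The eigenvalues of $\rho_k(\xi_k)$ are moderate, and their classes are the eigenvalues of $\rho_\omega(\xi)$. So we can choose eigenvalues $\alpha_k$ whose class is $1$, and nonzero linear forms $f_k$ on $\C^d$ with
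\[
f_k\circ\rho_k(\xi_k)=\alpha_kf_k.
\]

Let $W_k$ be the span of the forms $f_k\circ\rho_k(\gamma)$, $\gamma\in\Gamma$. By Lemma~\ref{lem:noether}, it is spanned by those with $\gamma\in B$. Among the bases of $W_k$ extracted from this finite family, choose one whose determinant has maximal modulus, say $f_k\circ\rho_k(w_1),\dots,f_k\circ\rho_k(w_r)$. The integer $r$ and the elements $w_i$ are the same for most $k$, and we ignore the other indices. By Cramer's rule, for $w\in B$ the coordinates of $f_k\circ\rho_k(w)$ in this basis have modulus at most one.

The map $\pi_k:\C^d\to\C^r$ whose components are these basis forms is onto and has invariant kernel. It defines a quotient representation $\rho'_k$. The $i$th row of $\rho'_k(s)$ consists of the coordinates of $f_k\circ\rho_k(w_is)$. These are bounded by $\sum_{w\in B}|p_{w_is,w}(\rho_k)|$, so $(\rho'_k)$ is moderate. Since $1\in B$, we also have $f_k=f'_k\circ\pi_k$, where $f'_k$ has coefficients of modulus at most one. Let $f'$ be the class of $(f'_k)$. Passing to the limit, we obtain
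\begin{equation}\label{eq:cyclic}
f'\circ\rho'_\omega(\xi)=f',\qquad
f'\circ\rho'_\omega(w_i)=\text{the $i$th coordinate on }K^r.
\end{equation}

Let $U\subset K^r$ be an irreducible subrepresentation of $\rho'_\omega$. We first check that $U$ is a composition factor of $\rho_\omega$. If not, the density theorem gives $\eta\in K[\Gamma]$ which acts as the identity on $U$ and as zero on all composition factors of $\rho_\omega$. Represent it by $(\eta_k)$. As $\rho_\omega(\eta)$ is nilpotent, all eigenvalues of $\rho_k(\eta_k)$ have class zero. The eigenvalues of $\rho'_k(\eta_k)$ are among them, so $\rho'_\omega(\eta)$ is nilpotent. This contradicts the choice of $\eta$.

By the second identity in~\eqref{eq:cyclic}, $f'$ does not vanish on $U$. By the first, $\xi$ does not act as zero on $U$. Hence $U$ is isomorphic to $T$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
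By~\eqref{eq:sandwich} and~\eqref{eq:finitetime}, $\lim_\omega t_k\lambda(\rho_k)\le a_n(\rho_\omega)/n$ for all $n$. This gives one inequality. For the other, apply Lemma~\ref{lem:ribet} to a composition factor $T$ with exponent $\lambda(\rho_\omega)$. For every $n$,
\[
\lim_\omega t_k\lambda(\rho_k)\ge\lim_\omega t_k\lambda(\rho'_k)\ge\lim_\omega\frac{t_kb_n(\rho'_k)}n\ge\frac{b_n(\rho'_\omega)}n.
\]
Every irreducible subrepresentation of $\rho'_\omega$ has exponent $\lambda(\rho_\omega)$. Lemma~\ref{lem:FK} therefore gives $\lim_nb_n(\rho'_\omega)/n\ge\lambda(\rho_\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Put $N(\rho)=1+\max_{s\in S}\log\|\rho(s)\|\ge1$, so that $|a_j(\rho)|\le jm_1N(\rho)$. The lower bound is~\eqref{eq:sandwich}. If the upper bound fails, there are $\epsilon>0$, $n_k\to\infty$ and $\rho_k$ such that
\[
t_k\bigl(a_{n_k}(\rho_k)/n_k-\lambda(\rho_k)\bigr)\ge\epsilon,\qquad\text{where }t_k=1/N(\rho_k).
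\]
The sequence $(\rho_k)$ is moderate. Fix $n$. Dividing $n_k$ by $n$ with remainder and using subadditivity, we get
\[
t_ka_{n_k}(\rho_k)/n_k\le t_ka_n(\rho_k)/n+2nm_1/n_k.
\]
Now~\eqref{eq:finitetime} and Proposition~\ref{prop:limit} give $a_n(\rho_\omega)/n-\lambda(\rho_\omega)\ge\epsilon$. This is false for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinity}]
For (1), conjugate so that $o_k=o$. The sequence is then moderate. For a matrix $A$ and a representation $\rho$ over any of our fields, define vectors in $\R^d$ by
\[
\kappa_j(A)=\log\|\wedge^jA\|-\log\|\wedge^{j-1}A\|,\qquad
\vec\lambda_j(\rho)=\lambda(\wedge^j\rho)-\lambda(\wedge^{j-1}\rho).
\]
Almost surely $\kappa(\rho(Z_n))/n\to\vec\lambda(\rho)$. For $A\in G$ we have $\dist(o,Ao)=|\kappa(A)|_2+O(1)$. Hence $\ell(\rho_k)=|\vec\lambda(\rho_k)|_2$ and $D(g)=|\kappa(\rho_\omega(g))|_2+O(1)$. Proposition~\ref{prop:limit}, applied to exterior powers, gives
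\[
\lim_\omega t_k\ell(\rho_k)=|\vec\lambda(\rho_\omega)|_2=\lim_nD(Z_n)/n.
\]
As $\omega$ is arbitrary, the sequence converges. Continuity is the case $t_k=1$, $o_k=o$.

For (2), we have $N(\rho_z)=O(\log|z|^{-1})$. For each $n$, dominated convergence gives $a_n(\rho_z)/\log|z|^{-1}\to a_n(\rho_{\mathrm{na}})$. By Theorem~\ref{thm:uniform}, the limits in $n$ and $z$ can be exchanged.
\end{proof}

\section{Convexity and open questions}\label{sec:questions}

The last section of~\cite{AGGHLU} discusses the singularity conjecture, since proved by B\'enard~\cite{Ben} and by Kosenko and Tiozzo~\cite{KT}. It also asks whether $\ell$ is strictly convex on $\T(M)$ and whether its minimum is unique. Azemar~\cite{Az} proved quasiconvexity up to a multiplicative constant. Both questions can be answered by combining properness with classical facts.

\begin{theorem}
Let $M$ be a closed orientable surface of genus at least two. The speed is real analytic on $\T(M)$ and strictly convex along Weil--Petersson geodesics. It has exactly one critical point, which is its minimum.
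\end{theorem}

\begin{proof}
Normalize the hyperbolic plane to have curvature $-1$. Let $\length_\rho$ denote translation length, and put $\ell_n(\rho)=\frac1n\Ebb\length_\rho(Z_n)$. On $\T(M)$, the law of large numbers for the spectral radius~\cite{AS} gives $\length_\rho(Z_n)/n\to\ell(\rho)$ in probability. Since $\length_\rho(Z_n)\le C\sum_{i\le n}|g_i|$, uniform integrability gives $\ell_n\to\ell$.

On quasi-Fuchsian space every nontrivial $\gamma$ is loxodromic. So $\length_\rho(\gamma)$ is locally the real part of a holomorphic function of $\rho$, and it is at most $C|\gamma|$, locally uniformly. The $\ell_n$ are therefore pluriharmonic and locally uniformly bounded. A subsequence converges to a pluriharmonic function which extends $\ell$. Hence $\ell$ is real analytic on $\T(M)$.

Wolpert~\cite{Wol} proved that the length of any closed geodesic is strictly convex along Weil--Petersson geodesics, and that any two points are joined by such a geodesic. So $\ell$ is convex. Suppose that it is affine on a geodesic segment. The metric is real analytic, so $\ell$ is affine on the maximal extension of this segment. Orient it so that $\ell$ is nonincreasing. By properness, the forward half stays in a compact set, so it is defined for all positive times. As $\ell\ge0$, the affine function is constant. The backward half then stays in a compact set too. We have found a complete geodesic along which a length function is bounded and strictly convex, which is impossible.

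A minimum exists by properness, and strict convexity excludes a second critical point.
\end{proof}

Theorem~\ref{thm:surface} covers the maximal and positive components. We have not settled whether, for simple groups, discreteness along an entire component is enough.

\begin{question}
Let $G$ be simple. Can a component of $\Hom(\pi_1(M),G)$ that consists of discrete faithful representations contain a representation with a twist?
\end{question}

Unlike the constants of~\cite{FT}, ours are not effective. Simple random walk on $\Z$, acting by diagonal matrices, shows that $\epsilon_n$ in Theorem~\ref{thm:uniform} cannot in general be $o(n^{-1/2})$.

\begin{question}
For finitely supported $\mu$, does Theorem~\ref{thm:uniform} hold with $\epsilon_n=O(n^{-1/2})$?
\end{question}

\begin{thebibliography}{AGG{+}23}
\small

\bibitem[AS21]{AS} R.~Aoun and C.~Sert. Law of large numbers for the spectral radius of random matrix products. \emph{Amer. J. Math.} 143, 2021.

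\bibitem[AEV23]{AEV} A.~Avila, A.~Eskin and M.~Viana. Continuity of the Lyapunov exponents of random matrix products. arXiv:2305.06009.

\bibitem[Aze23]{Az} A.~Azemar. Bounds for the random walk speed in terms of the Teichm\"uller distance. arXiv:2305.04627.

\bibitem[AGG{+}23]{AGGHLU} A.~Azemar, V.~Gadre, S.~Gou\"ezel, T.~Haettel, P.~Lessa and C.~Uyanik. Random walk speed is a proper function on Teichm\"uller space. \emph{J. Mod. Dyn.} 19:815--832, 2023.

\bibitem[Bar26]{Bar} P.~G. Barrientos. Pointwise H\"older continuity of Lyapunov exponents of random matrix products. arXiv:2610.12698.

\bibitem[B\'en26]{Ben} T.~B\'enard. Proof of the singularity conjecture for discrete subgroups of $\SL_2(\R)$. arXiv:2609.17506.

\bibitem[BGL{+}24]{BGLPW} J.~Beyrer, O.~Guichard, F.~Labourie, B.~Pozzetti and A.~Wienhard. Positivity, cross-ratios and the collar lemma. Preprint, 2024.

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste and M.-F. Roy. \emph{Real algebraic geometry}. Springer, 1998.

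\bibitem[BV17]{BV} C.~Bocker-Neto and M.~Viana. Continuity of Lyapunov exponents for random two-dimensional matrices. \emph{Ergodic Theory Dynam. Systems} 37, 2017.

\bibitem[BIPP23]{BIPP} M.~Burger, A.~Iozzi, A.~Parreau and M.~B. Pozzetti. The real spectrum compactification of character varieties. arXiv:2311.01892.

\bibitem[BIW10]{BIW} M.~Burger, A.~Iozzi and A.~Wienhard. Surface group representations with maximal Toledo invariant. \emph{Ann. of Math.} 172, 2010.

\bibitem[DF19]{DF} R.~Dujardin and C.~Favre. Degenerations of $\SL(2,\C)$ representations and Lyapunov exponents. \emph{Ann. H. Lebesgue} 2, 2019. arXiv:1803.07324.

\bibitem[FG24]{FG} C.~Favre and C.~Gong. Non-Archimedean techniques and dynamical degenerations. arXiv:2406.15892.

\bibitem[FT26]{FT} K.~Fujiwara and R.~Tanaka. Drift and joint minimal displacement for groups acting on hyperbolic spaces. arXiv:2610.19787.

\bibitem[Fur63]{Fur} H.~Furstenberg. Noncommuting random products. \emph{Trans. Amer. Math. Soc.} 108, 1963.

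\bibitem[FK83]{FK} H.~Furstenberg and Y.~Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.} 46, 1983.

\bibitem[Gol88]{Gol} W.~Goldman. Topological components of spaces of representations. \emph{Invent. Math.} 93, 1988.

\bibitem[Gou22]{Gou} S.~Gou\"ezel. Exponential bounds for random walks on hyperbolic spaces without moment conditions. \emph{Tunis. J. Math.} 4, 2022.

\bibitem[GLW21]{GLW} O.~Guichard, F.~Labourie and A.~Wienhard. Positivity and representations of surface groups. arXiv:2106.14584.

\bibitem[Hen84]{Hen} H.~Hennion. Loi des grands nombres et perturbations pour des produits r\'eductibles de matrices al\'eatoires ind\'ependantes. \emph{Z. Wahrsch. Verw. Gebiete} 67, 1984.

\bibitem[Ize22]{Ize} H.~Izeki. Isometric group actions with vanishing rate of escape on CAT(0) spaces. arXiv:2204.00206.

\bibitem[KT26]{KT} P.~Kosenko and G.~Tiozzo. Singularity of harmonic measure for finitely supported random walks. arXiv:2609.19115.

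\bibitem[Par12]{Par} A.~Parreau. Compactification d'espaces de repr\'esentations de groupes de type fini. \emph{Math. Z.} 272, 2012.

\bibitem[Rib76]{Rib} K.~Ribet. A modular construction of unramified $p$-extensions of $\mathbb Q(\mu_p)$. \emph{Invent. Math.} 34, 1976.

\bibitem[Ric88]{Ric} R.~W. Richardson. Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups. \emph{Duke Math. J.} 57, 1988.

\bibitem[Wol87]{Wol} S.~Wolpert. Geodesic length functions and the Nielsen problem. \emph{J. Differential Geom.} 25, 1987.

\end{thebibliography}
\end{document}
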